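\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[letterpaper,margin=2.75cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{observation}{Observation}
\newcommand{\proof}{\noindent{\bf Proof}\ }
\newcommand{\qed}{\hfill$\diamondsuit$\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Esp}{E_{\rm sp}}

\begin{document}
\title{Code Decompositions that Attain the Optimal Error Exponent\\ Near Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Code decompositions are used to design binary linear codes with polynomial-time encoding and decoding whose error exponent is asymptotically optimal as the rate approaches capacity. On a binary memoryless symmetric channel of dispersion $V$, at a gap $\delta$ from capacity, the exponent is $(1-o(1))\delta^2/2V$. This matches the sphere-packing bound and is four times the Blokh--Zyablov exponent. A new upper bound shows that successive decoding cannot remove the $o(1)$ term. For every decomposition, linear or not, the exponent is strictly below the sphere-packing bound once a constant fraction of the information bits is decided before a constant fraction of the frozen bits is used.
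\end{abstract}

\section{Introduction}

Polar codes, due to Ar{\i}kan \cite{Arikan}, reach the capacity $C$ of every binary memoryless symmetric (BMS) channel with $O(N\log N)$ operations, where $N$ is the code length. They are built by iterating a $2\times2$ kernel and are decoded bit by bit, using successive cancellation (SC). Ar{\i}kan and Telatar \cite{AT} found that at a fixed rate below $C$ their error probability is roughly $2^{-\sqrt N}$.

Korada \textit{et al.} \cite{Korada} raised the power of $N$ by using larger linear kernels. Presman \textit{et al.} \cite{Presman} viewed a kernel as a code decomposition, that is, a repeated partition of the space into sub-codes. In this way they found non-linear kernels that beat all linear kernels of the same size. Guruswami \textit{et al.} \cite{GRY} and Wang and Duursma \cite{WD} showed that large kernels also approach capacity at nearly the optimal speed. For each fixed kernel, however, the power of $N$ remains below $1$.

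The best codes of rate $R$ have error probability $e^{-NE}$ with $E>0$. Shannon, Gallager and Berlekamp \cite{SGB} proved that $E$ is at most the sphere-packing exponent $\Esp(R)$. Random linear codes attain this bound at all rates close enough to $C$ \cite{Gallager}. If $V$ denotes the dispersion of the channel, then (see \cite{AW})
\begin{equation}\label{eq:sp}
\Esp(R)=(1+o(1))\,\frac{(C-R)^2}{2V},\qquad R\to C .
\end{equation}

Forney \cite{Forney} obtained a positive exponent with polynomial-time decoding by concatenation. Near capacity it is of order $(C-R)^3$. Blokh and Zyablov \cite{BZ} decomposed the inner code into many levels, each with its own outer code. Near capacity their exponent is
\begin{equation}\label{eq:bz}
\max_{R<r<C}\ (r-R)\left(\int_0^r\frac{dx}{E_{\rm rand}(x)}\right)^{-1}=(1+o(1))\,\frac{(C-R)^2}{8V},
\end{equation}
where $E_{\rm rand}$ is the random coding exponent. Expander constructions \cite{BaZe,WL} reduced the decoding time of these schemes. Thommesen \cite{Thommesen} showed that concatenated codes attain $E_{\rm rand}$, but under maximum-likelihood decoding. Apart from the erasure channel, where decoding is linear algebra, we know of no published polynomial-time scheme that improves on (\ref{eq:bz}) near capacity.

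In this paper, we close the gap between (\ref{eq:sp}) and (\ref{eq:bz}). For every BMS channel, every $\epsilon>0$ and every rate close enough to $C$, we construct linear codes with polynomial-time decoding and exponent at least
$$
(1-\epsilon)\,\frac{(C-R)^2}{2V}
$$
(Theorem \ref{thm:main}). We also prove that no decomposition decoded in genuinely successive stages attains $\Esp(R)$ exactly, even with unlimited computation (Theorem \ref{thm:upper}).

The loss in (\ref{eq:bz}) arises because each outer code must be protected against a different worst distribution of the noise among the inner blocks. We make essentially all the outer codes face the same event. First, we construct a decomposition into many layers, which carry nearly equal shares of every fluctuation of the noise. Second, we advance these layers along diagonals. The number of erasures that an inner block contributes to an outer code is then proportional to its excess noise, so only the total noise matters.

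Several ingredients have precedents. Massey \cite{Massey} split the quaternary erasure channel into two perfectly correlated layers, and Ingber and Feder \cite{IF} studied the exponent of multistage decoding for a given labeling. Diagonal schedules appear in the work of Foschini \cite{Foschini} and in the universal polar codes of Hassani and Urbanke \cite{HU}. Our layers exhibit superconcentration in the sense of Chatterjee \cite{Chatterjee}. The upper bound combines Haroutunian's change of measure \cite{Haroutunian} with an averaging argument related to Montanari's pinning lemma \cite{Montanari}.

The rest of the paper proceeds as follows. Section \ref{sec:prelim} fixes the notation. Section \ref{sec:upper} develops the upper bound. Section \ref{sec:balanced} constructs the balanced decompositions, and Section \ref{sec:codes} turns them into codes. These two sections can be read independently of Section \ref{sec:upper}.

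\section{Preliminaries}\label{sec:prelim}

We write $x^+=\max(x,0)$, and $\sd(\cdot)$ for the standard deviation. Rates, entropies and $\log$ are in base $2$. Error exponents and the divergence $D(\cdot\|\cdot)$ are in base $e$.

We fix a BMS channel with a finite output alphabet and capacity $0<C<1$. Its output alphabet carries an involution $y\mapsto\bar y$. There is a noise law $w$ such that the output is $Z$ on input $0$ and $\bar Z$ on input $1$, where $Z\sim w$. Any other noise law $\nu$ defines a BMS channel in the same way. We denote its capacity by $I(\nu)$, which is a convex function of $\nu$. Then
$$
\Esp(R)=\min\{D(\nu\|w)\,:\,I(\nu)\le R\}.
$$

\begin{observation}\label{obs:ratio}
If $0<I(\nu)<1$, then the ratio $\nu(\bar z)/\nu(z)$ is not constant on the support of $\nu$.
\end{observation}
Indeed, if the ratio is identically zero, the channel is noiseless. If it is a non-zero constant, the constant equals its own reciprocal and the channel is useless.

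For a uniform input bit $X$ with output $Y$, the dispersion is $V=\Var(-\log P(X|Y))$. By Observation \ref{obs:ratio}, $V>0$. Moreover, some $z$ has $w(z)w(\bar z)>0$. The uniform law on $\{z,\bar z\}$ has capacity zero, so $\Esp(R)$ is finite.

\begin{definition}
A decomposition of length $N$ is a bijection $g:\{0,1\}^N\to\{0,1\}^N$, not necessarily linear. For $0\le i\le N$, a sub-code at the cut $i$ is the set of all words $g({\bf u})$ for which the first $i$ bits of $\bf u$ have given values. A code is obtained by declaring some coordinates of $\bf u$ frozen and the others information bits. All the bits are uniform and independent, and the receiver knows the frozen ones.
\end{definition}

For linear decompositions under SC decoding, the symmetry of the channel makes the frozen values irrelevant, as in \cite{Arikan}.

\begin{definition}
A decoder is successive at the cut $i$, with list size $L$, if it forms two lists of size at most $L$. The first is a list of values for the first $i$ bits of $\bf u$. It depends only on the channel output and on the frozen bits before the cut. The second is a list of values for $\bf u$, and may use all the frozen bits. The decoder errs if either list misses the true value. We denote the error probability by $P_e$.
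\end{definition}

SC and SC list decoders are successive at every cut. Multistage decoders are successive at the end of each stage.

\section{An Upper Bound on the Exponent of Successive Decoding}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $0<R<C$ and $\theta>0$. There is $\gamma>0$ such that the following holds for all large $N$. Consider a code of length $N$ and rate at least $R$, given by any decomposition. Suppose a cut has at least $\theta N$ information bits before it and at least $\theta N$ frozen bits after it. Then every decoder that is successive at this cut, with list size at most $2^{\gamma N}$, satisfies
\begin{equation}\label{eq:upper}
P_e\ \ge\ e^{-N(\Esp(R)-\gamma)} .
\end{equation}
\end{theorem}

Under the noise law that defines $\Esp(R)$, neither stage has any slack. We will rearrange the noise, without changing its composition, so as to overload the second stage.

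Put $E=\Esp(R)>0$, and let $\nu$ attain the minimum in its definition. The law $\nu_\lambda=(1-\lambda)\nu+\lambda w$ satisfies $D(\nu_\lambda\|w)\le(1-\lambda)E$. In particular, minimality forces $I(\nu)=R$.

Suppose the theorem fails. Then there is a sequence of codes satisfying its hypotheses, with $N\to\infty$, $\log L=o(N)$ and $P_e\le e^{-N(E-o(1))}$. Let $r_1,f_1$ be the numbers of information and frozen bits before the cut, and $r_2,f_2$ the numbers after it. Let $\bf X$ be the input, $\bf Y$ the output, and $T$ the sub-code at the cut that contains $\bf X$.

Let $P$ be the true law of $({\bf X},{\bf Y})$. For any other law $Q$ and any constant $c>0$,
\begin{equation}\label{eq:change}
Q(\text{error})\le Q\{\ln(Q/P)>N(E-c)\}+e^{N(E-c)}P_e ,
\end{equation}
and the last term tends to zero. In the next two lemmas the noise is i.i.d.\ with law $\nu$.

\begin{lemma}\label{lem:calib}
(i) $I({\bf X};{\bf Y}|T)\le RN-r_1+o(N)$.

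(ii) A list of at most $2^{\theta N/2}$ words determined by $({\bf Y},T)$ contains $\bf X$ with probability $o(1)$.
\end{lemma}
\proof
Fix $\lambda>0$. By (\ref{eq:change}) and the law of large numbers, the decoder errs with probability $o(1)$ under noise $\nu_\lambda$. Trying all values of the first $f_1$ frozen bits therefore gives $L2^{f_1}$ candidates for $T$, computed from the output alone.

The noise laws $\nu$ and $\nu_\lambda$ can be coupled so that, with probability $1-o(1)$, the two outputs differ in at most $2\lambda N$ places. We try all such modifications of $\bf Y$, and let $\lambda\to0$ slowly. This gives a list of size $2^{f_1+o(N)}$, determined by $\bf Y$, that contains $T$ with probability $1-o(1)$.

Hence $H(T|{\bf Y})\le f_1+o(N)$, and $I(T;{\bf Y})\ge r_1-o(N)$. Since $I({\bf X};{\bf Y})=RN$, statement \textit{(i)} follows.

For \textit{(ii)}, combine the two lists. As $f_1\le(1-R-\theta)N$, we obtain at most $2^{(1-R-\theta/2+o(1))N}$ words determined by $\bf Y$. But $-\frac1N\log P({\bf X}|{\bf Y})\to1-R$ in probability, so this list contains $\bf X$ with probability $o(1)$.
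\qed

For a set $O$ of coordinates and $i\notin O$, let $p_i^O$ be the posterior probability, given $(T,{\bf Y}_O)$, of the true value of $X_i$. Choose uniformly a set $O$ of size $k$ and distinct $i,i'\notin O$. Averaging over this choice, define
$$
j_k=I(X_i;Y_i|T,{\bf Y}_O),\qquad e_k=H(X_i|T,{\bf Y}_O),\qquad d_k=\E\,|p_i^O-p_{i'}^O| .
$$
Note that $j_k=H(Y_i|T,{\bf Y}_O)-H(\nu)$. Thus $j_k$ and $e_k$ are non-increasing sequences in $[0,1]$. By the chain rule, $\sum_{l<k}j_l$ is the average of $I({\bf X};{\bf Y}_O|T)$ over $|O|=k$.

\begin{lemma}\label{lem:spread}
There is $c_0>0$, depending only on $\theta$, with the following property. If $(1-\theta/2)N\le k\le N-4$ and $e_k-e_{k+2}=o(1)$, then $\max(d_k,d_{k+1},d_{k+2})>c_0$ for large $N$.
\end{lemma}
\proof
Choose $\alpha\in(0,1/2)$ with binary entropy less than $\theta/2$, and put $c_0=\alpha\theta^2/128$. Suppose that the three quantities are at most $c_0$. Let $O$ be a uniform set of size $k+2$. For every coordinate $i$, put $p_i=p_i^{O\setminus\{i\}}$.

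We first show that the $p_i$ are nearly equal. Take uniform distinct $i,i'$, and let $O'=O\setminus\{i,i'\}$. Given which of $i,i'$ belong to $O$, the triple $(O',i,i')$ is uniform, with $|O'|\in\{k,k+1,k+2\}$. Either $p_i=p_i^{O'}$, or $|O'|\le k+1$ and $p_i$ uses the additional output $Y_{i'}$. In the latter case Pinsker's inequality gives $\E|p_i-p_i^{O'}|\le\sqrt{e_k-e_{k+2}}$. Therefore $\E|p_i-p_{i'}|\le c_0+o(1)$. Setting $\bar p=\frac1N\sum_ip_i$ and $\Gamma=\frac1N\sum_i|p_i-\bar p|$, we get $\E\Gamma\le c_0+o(1)$.

Next we show that they are not all close to $1/2$. For $l\ge k$ and large $N$, monotonicity and Lemma \ref{lem:calib}\textit{(i)} give
$$
j_l\le\frac{R-\theta+o(1)}{1-\theta/2}\le R-\frac\theta2 .
$$
By concavity, an input law $(p,1-p)$ yields mutual information at least $R(1-2|p-1/2|)$. Hence $\E|p_i-1/2|\ge\theta/4$ for uniform $i$, and $\E|\bar p-1/2|\ge3\theta/16-o(1)$.

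Since $|\bar p-1/2|\le1/2$, the event $|\bar p-1/2|\ge\theta/16$ has probability at least $\theta/4-o(1)$. By Markov's inequality, $\Gamma>\alpha\theta/16$ has probability at most $\theta/8+o(1)$. So with probability at least $\theta/8-o(1)$, all but $\alpha N$ of the $p_i$ lie strictly on one side of $1/2$.

Now guess each $X_i$ as its more likely value given $(T,{\bf Y}_{O\setminus\{i\}})$. On the above event, $\bf X$ is within distance $\alpha N$ of this guess or of its complement. For large $N$ there are at most $2^{\theta N/2}$ such words. Fixing the best $O$, we contradict Lemma \ref{lem:calib}\textit{(ii)}.
\qed

\noindent{\bf Proof of Theorem \ref{thm:upper}}\
Let $\tau>0$ be a small constant, and put $s_m=\lfloor\tau^{2m}\theta N/2\rfloor$. By monotonicity, some $0\le m\le\lceil\tau^{-2}\rceil$ satisfies $j_{N-s_m}-j_{N-s_{m+1}}\le\tau^2$. The interval $[N-s_m,N-s_m/2]$ has length $\Omega(N)$, so it contains $k$ and $k+2$ with $e_k-e_{k+2}=O(1/N)$. By Lemma \ref{lem:spread}, it contains a value $k$ with $d_k>c_0$. Fix this value and put $s=N-k=\Omega(N)$. Since $s_{m+1}\le2\tau^2s+1$,
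\begin{equation}\label{eq:flat}
s\,j_k\le\sum_{l=k}^{N-1}j_l+3\tau^2s+1 .
\end{equation}

We now define a law $Q$. Let $\omega$ consist of a uniform set $O$ of size $k$ and a uniform matching of the other coordinates into $\lfloor s/2\rfloor$ pairs. On $O$, draw the noise i.i.d.\ from $\nu$. Outside $O$, draw it i.i.d.\ from $\nu'=\nu_\lambda$, where $\lambda=\tau^2/E$. By Observation \ref{obs:ratio}, there are $z,z'$ in the support of $\nu$ with
$$
\Delta=\nu(z)\nu(\bar z')-\nu(\bar z)\nu(z')>0 .
$$
Whenever a pair has received the two noise symbols $z$ and $z'$, redistribute them. The coordinate with the larger $p_i^O$ gets $z$ with probability $(1+\tau)/2$, ties being broken by index. This multiplies the probability of the noise on a pair by a factor $\xi\in\{1,1+\tau,1-\tau\}$, and $\E_Q\ln\xi\le\tau^2$.

Redistribution does not change the composition of the noise. Thus $\ln(Q/P)$ is distributed as a sum of independent bounded terms, with mean at most
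$$
kE+s(1-\lambda)E+s\tau^2/2=NE-s\tau^2/2 .
$$
By (\ref{eq:change}), the decoder errs with probability $o(1)$ under $Q$. Its second list depends only on $\bf Y$, $T$ and the last $f_2$ frozen bits. Since $H({\bf X}|T)=r_2+f_2$, Fano's inequality gives
\begin{equation}\label{eq:fano}
I_Q({\bf X};{\bf Y}|T,\omega)\ge r_2-o(N).
\end{equation}

We next bound the same quantity from above. For $i\notin O$, let $q_i$ be the law of the output when $X_i$ follows its posterior given $(T,{\bf Y}_O)$ and the noise is $\nu'$. Then $\log q_i(Y_i)=\psi(p_i^O,Z_i)$, where
$$
\psi(p,y)=\log\big(p\,\nu'(y)+(1-p)\,\nu'(\bar y)\big).
$$
Replacing the conditional law of the outputs outside $O$ by $\prod_iq_i$ gives
\begin{equation}\label{eq:var}
I_Q({\bf X};{\bf Y}|T,\omega)\le\sum_{l<k}j_l+\E_Q\sum_{\rm pairs}\log\xi+\E_Q\sum_{i\notin O}\big(\log\nu'(Z_i)-\psi(p_i^O,Z_i)\big).
\end{equation}
The middle term is at most $\tau^2s$. Without redistribution, the last term would be at most $s(j_k+\lambda)$, because mutual information is convex in the channel.

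Redistribution lowers the last term. Differentiation gives
$$
\frac{d}{dp}\big(\psi(p,z)-\psi(p,z')\big)\ \ge\ \nu'(z)\nu'(\bar z')-\nu'(\bar z)\nu'(z')\ \ge\ \Delta/2
$$
for small $\tau$. In each pair $\{i,i'\}$, redistribution moves probability $\tau\nu'(z)\nu'(z')$ to the arrangement with the larger sum of $\psi$ values. Put $c_1=\nu(z)\nu(z')\Delta/4$. For small $\tau$, each pair thus lowers the last term by at least $c_1\tau\,\E|p_i^O-p_{i'}^O|\ge c_0c_1\tau$.

Combining this with (\ref{eq:flat}), (\ref{eq:var}), Lemma \ref{lem:calib}\textit{(i)} and $RN-r_1\le r_2$, we obtain
$$
I_Q({\bf X};{\bf Y}|T,\omega)\le r_2+s\Big((4+1/E)\tau^2-c_0c_1\tau/2\Big)+o(N).
$$
For small $\tau$ this contradicts (\ref{eq:fano}).
\qed

The gap $\gamma$ depends on $\theta$. For decompositions with a product structure it can be made uniform.

\begin{corollary}\label{cor:product}
Let $0<R<C$. There are $\theta,\gamma>0$ such that (\ref{eq:upper}) holds, for large $N$, for every code of rate at least $R$ and every decoder with the following property. There are cuts $0=i_0<i_1<\dots<i_t=N$, at most $\theta N$ apart, at which the decoder is successive with list size at most $2^{\gamma N}$, and at which each sub-code is a Cartesian product over blocks of at most $\theta N$ coordinates.
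\end{corollary}
\proof
Let $\theta\le R/10$ and $\gamma\le\theta$. Take the first of these cuts with $f_2\le2\theta N$. If $r_1\ge\theta N$, it is not the cut $0$, so $f_2>\theta N$ and Theorem \ref{thm:upper} applies.

Otherwise the sub-code $T$ has rate at least $R/2$. Order its blocks by decreasing rate, and let $A$ be the shortest initial run with at least $10\theta N/R$ coordinates. Then $|A|\le(10/R+1)\theta N$, and $A$ carries at least $5\theta N$ bits. Choose $z$ with $w_0=\min(w(z),w(\bar z))>0$. Let $Q$ force the output $z$ on all of $A$. Then $Q\le w_0^{-|A|}P$ and $H_Q({\bf X}|{\bf Y},T)\ge5\theta N$. By Fano's inequality $Q(\text{error})\ge\theta$ for large $N$, so $P_e\ge\theta w_0^{|A|}$. This implies (\ref{eq:upper}) when $\theta$ and $\gamma$ are small.
\qed

The corollary covers multistage decoding of concatenated codes with many small levels and many inner blocks, whatever the inner decomposition and the outer codes may be.

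\section{Designing Balanced Decompositions}\label{sec:balanced}

Let $\bf X$ be uniform on $\F_2^b$, and let $\bf Y$ be the channel output. For a linear code $T\subseteq\F_2^b$, define
$$
\eta(T)=-\log P({\bf X}\,|\,{\bf Y},{\bf X}+T).
$$
This is the information still missing once the coset of $T$ is known. We write $\eta_0=\eta(\F_2^b)$. It has mean $b(1-C)$ and variance $bV$. For the Cartesian power $T^n$, the variable $\eta(T^n)$ is a sum of $n$ independent copies of $\eta(T)$.

\begin{definition}
Consider a chain of linear codes $\F_2^b=T_0\supseteq T_1\supseteq\dots\supseteq T_K=\{0\}$. The information of its layer $a$ is $h_a=\eta(T_{a-1})-\eta(T_a)$. The chain is $\epsilon$-balanced if
$$
\sd\left(h_a-\frac{\eta_0}{K}\right)\le\epsilon\,\frac{\sqrt{bV}}K,\qquad a=1,\dots,K .
$$
\end{definition}

Since $\sum_ah_a=\eta_0$, every chain satisfies $\sum_a\sd(h_a)\ge\sqrt{bV}$. A balanced chain nearly attains equality.

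\begin{example}
Splitting the coordinates into $K$ equal groups gives independent layers, and $\sum_a\sd(h_a)=\sqrt{KbV}$. In contrast, the two bits of a symbol sent over the quaternary erasure channel are erased together \cite{Massey}. They form two layers with $h_1=h_2$.
\end{example}

We show that every BMS channel can imitate the second behavior. The tool is a standard random binning estimate.

\begin{lemma}\label{lem:clip}
For every linear code $T$ and every integer $j\ge0$, there is a linear sub-code $T'\subseteq T$ with
$$
\E\big(\eta(T')-(\eta(T)-j)^+\big)^2\le8 .
$$
\end{lemma}
\proof
Let $T'=T\cap\ker H$, where $H$ is a uniform binary matrix with $j$ rows. Put $\zeta=\eta(T')-(\eta(T)-j)^+$. Each word of ${\bf X}+T$ other than $\bf X$ lies in ${\bf X}+T'$ with probability $2^{-j}$. Averaging over $H$ alone,
$$
\E_H2^{\eta(T')}=\E_H\sum_{{\bf x}\in{\bf X}+T'}\frac{P({\bf x}|{\bf Y})}{P({\bf X}|{\bf Y})}\le1+2^{\eta(T)-j},
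$$
so $\E2^{\zeta}\le2$. Also, $\eta(T)-\eta(T')=-\log P(H{\bf X}|{\bf Y},{\bf X}+T)$, and $H{\bf X}$ takes at most $2^j$ values. Hence $\E2^{\eta(T)-\eta(T')}\le2^j$. Since $\eta(T')\ge0$, we have $2^{-\zeta}\le1+2^{\eta(T)-\eta(T')-j}$, so $\E2^{-\zeta}\le2$. Finally, $\zeta^2\le2\cdot2^{|\zeta|}$ gives $\E\zeta^2\le8$, and some $H$ does as well as the average.
\qed

We apply the lemma many times, each time with $j$ far below the typical value of $\eta$. The small linear effects of these steps accumulate. Their non-linear effects add only in quadrature, and remain negligible.

\begin{proposition}\label{prop:balanced}
For every $K\ge1$ and $0<\epsilon<1$, there is an $\epsilon$-balanced chain with $K$ layers.
\end{proposition}
\proof
Let $G$ be a standard normal variable with distribution function $\Phi$. Put
$$
\kappa=6K/\epsilon,\qquad f(x)=(x+\kappa)^+,\qquad\alpha=\Var f(G),\qquad\beta=\Phi(\kappa).
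$$
If $(G,G')$ is jointly normal, integration by parts gives $\Cov(f(G),G')=\beta\Cov(G,G')$. Consequently $\alpha-\beta^2=\min_\lambda\Var(f(G)-\lambda G)$. Taking $\lambda=1$ and using $\Phi(-\kappa-u)\le e^{-\kappa u}\Phi(-\kappa)$, we get
$$
0\le\alpha-\beta^2\le\int_0^\infty2u\,\Phi(-\kappa-u)\,du\le\frac{2(1-\beta)}{\kappa^2}.
$$
As $2/\kappa^2\le\beta$, this implies $\alpha\le\beta$. Therefore, for every $l\ge1$,
\begin{equation}\label{eq:residual}
\alpha^l-\beta^{2l}\le l\beta^{l-1}(\alpha-\beta^2)\le\frac2{\kappa^2}\,l\beta^{l-1}(1-\beta)\le\frac2{\kappa^2}.
\end{equation}

For a linear code $T$ of length $b$, define
$$
v(T)=\frac{\Var\eta(T)}{bV},\qquad c(T)=\frac{\Cov(\eta(T),\eta_0)}{bV}.
$$
Both are unchanged by taking Cartesian powers. Suppose that $v(T)>0$. Let $\mu>0$ and $\varsigma>0$ be the mean and standard deviation of $\eta(T)$. For large $n$, apply Lemma \ref{lem:clip} to $T^n$ with $j=\lfloor n\mu-\kappa\varsigma\sqrt n\rfloor$. The resulting sub-code $T'$ satisfies
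$$
\frac{\eta(T')}{\varsigma\sqrt n}=f\left(\frac{\eta(T^n)-n\mu}{\varsigma\sqrt n}\right)+o(1)\qquad\text{in }L^2 .
$$
The normalized pair $(\eta(T^n),\eta(\F_2^{nb}))$ obeys the central limit theorem and has bounded fourth moments. Since $f$ is Lipschitz, it follows that
$$
v(T')\to\alpha\,v(T),\qquad c(T')\to\beta\,c(T)\qquad(n\to\infty).
$$

Start from the code $\F_2$, for which $v=c=1$, and repeat this step. At each step, replace all the earlier codes by their $n$-th powers. For any $t$, we obtain a chain $\F_2^b=S_0\supseteq\dots\supseteq S_t$ in which $v(S_l)$ and $c(S_l)$ are as close as we wish to $\alpha^l$ and $\beta^l$. By (\ref{eq:residual}), we can thus ensure that
$$
\frac{\Var\big(\eta(S_l)-\beta^l\eta_0\big)}{bV}=v(S_l)-2\beta^lc(S_l)+\beta^{2l}\le\frac4{\kappa^2},\qquad0\le l\le t .
$$

Choose $t$ with $\beta^t\le1/K$. For $0\le a<K$, let $T_a=S_l$, where $l$ is the least index with $\beta^l\le1-a/K$. Then $|\beta^l-(1-a/K)|\le1-\beta\le1/\kappa$. With $T_K=\{0\}$, we have
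$$
\sd\big(\eta(T_a)-(1-a/K)\eta_0\big)\le3\sqrt{bV}/\kappa,\qquad0\le a\le K .
$$
Subtracting consecutive terms gives $\sd(h_a-\eta_0/K)\le6\sqrt{bV}/\kappa=\epsilon\sqrt{bV}/K$.
\qed

\section{Designing Codes from Balanced Decompositions}\label{sec:codes}

As is customary, arithmetic operations on the channel probabilities are counted at unit cost.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is $R_0<C$ with the following property. For each $R\in(R_0,C)$ and all large $N$, there is a binary linear code of length $N$ and rate at least $R$ that can be constructed, encoded and decoded in deterministic time polynomial in $N$, and whose error probability for every codeword is at most
$$
\exp\left(-N(1-\epsilon)\frac{(C-R)^2}{2V}\right).
$$
\end{theorem}

The proof occupies the rest of this section.

\subsubsection*{Parameters}

Fix an integer $m\ge3$, and put $K=m^3$ and $J=m^2$. Take a $(1/m)$-balanced chain with $K$ layers, of length $b$. Then
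$$
0<\sd(h_a)\le\sigma:=(1+1/m)\sqrt{bV}/K .
$$
Let $d_a=\dim T_{a-1}-\dim T_a$. Choose linear coordinates ${\bf X}\leftrightarrow(U_1,\dots,U_K)$, with $U_a\in\F_2^{d_a}$, such that $(U_1,\dots,U_a)$ labels the coset ${\bf X}+T_a$. Then $h_a=-\log P(U_a|{\bf Y},U_1,\dots,U_{a-1})$.

The means $\mu_a=\E h_a$ sum to $b(1-C)$. Each satisfies $\mu_a<d_a$, because equality would make $h_a$ constant. Fix $B\ge1$ with $|h_a-\mu_a|\le B$ almost surely for all $a$. Bernstein's bound states that
\begin{equation}\label{eq:mgf}
\ln\E e^{\lambda(h_a-\mu_a)}\le\frac{\lambda^2\sigma^2}{2(1-\lambda B)},\qquad0\le\lambda<1/B .
\end{equation}
For $y>0$ and $\lambda=y/(\sigma^2+By)$, subtracting the right-hand side from $\lambda y$ leaves
$$
\phi(y):=\frac{y^2}{2(\sigma^2+By)} .
$$

Define $t$ by
\begin{equation}\label{eq:t}
C-R=(1+25/m)\,Kt/b .
\end{equation}
By taking $R$ close to $C$, we may assume that $t$ is as small as we wish in terms of $m$ and the chain. All these parameters are now fixed, while the number $M$ of inner blocks tends to infinity. Put
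$$
s=\lceil\log(JM)\rceil,\qquad n=\lfloor ms/t\rfloor,\qquad N=Mnb .
$$
Thus $s\ge nt/m$ and $s/n\to t/m$. Below, $o(1)$ refers to $M\to\infty$.

\subsubsection*{The Inner Decomposition}

An inner block consists of $n$ words of length $b$. Collecting their $a$-th layers gives a word ${\bf U}_a\in\F_2^{nd_a}$. Its information
$$
H_a=-\log P({\bf U}_a|{\bf Y},{\bf U}_1,\dots,{\bf U}_{a-1})
$$
is a sum of $n$ independent copies of $h_a$. Here $\bf Y$ is the output of the block, and posteriors always refer to a uniform input.

Regard ${\bf U}_a$ as an element of $\F_{2^{nd_a}}$, and multiply it by a non-zero element $\omega_a$. Cut the product into a \emph{head}, followed by \emph{symbols} $S_{a,1},\dots,S_{a,r_a}$ of $s$ bits each, where
$$
r_a=\lfloor n(d_a-\mu_a)/s\rfloor .
$$
The length of the head lies in $[n\mu_a,n\mu_a+s)$. We have $r_a=O(1/t)$, uniformly in $M$, and $r_a>J$ for small $t$. The map from the block to its heads and symbols is a linear bijection.

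Suppose that $\bf Y$ and the earlier layers are known, together with the head and the first $r$ symbols of layer $a$. An \emph{$(r,l)$-candidate} is a word $\bf u$ that has this head and these symbols and satisfies
$$
-\log P({\bf u}|{\bf Y},{\bf U}_1,\dots,{\bf U}_{a-1})\le n\mu_a+ls .
$$
A candidate is \emph{false} if it differs from ${\bf U}_a$. We use only the pairs $(r,r-1)$ for $0\le r\le J$, and $(r,r/2)$ for $J\le r<r_a$. Let $c$ be an upper bound on their number that does not depend on $M$ or $a$.

\begin{lemma}\label{lem:hash}
The multiplier $\omega_a$ can be chosen so that, for each pair $(r,l)$ in use, a false $(r,l)$-candidate exists with probability at most $c\,2^{-(r-l)s}$.
\end{lemma}
\proof
At most $2^{n\mu_a+ls}$ words satisfy the inequality in the definition. Choose $\omega_a$ uniformly. For ${\bf u}\ne{\bf U}_a$, the element $\omega_a({\bf u}-{\bf U}_a)$ is uniform among the non-zero elements. Its head and first $r$ symbols therefore vanish with probability at most $2^{-n\mu_a-rs}$. So the probability in question averages to at most $2^{-(r-l)s}$. Divide each probability by this bound and sum over the pairs. The sum has mean at most $c$, and we choose $\omega_a$ that minimizes it.
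\qed

By linearity and the symmetry of the channel, $H_a$ and the existence of false candidates depend only on the noise in the block. Their laws are thus the same for every input, and different blocks are independent.

\subsubsection*{The Outer Codes}

We divide the symbols of the $M$ inner blocks into stages, ordered as follows.
\begin{itemize}
\item For $k=2,\dots,K+J$, the \emph{diagonal stage} $k$ contains, from every block, the symbols $S_{a,r}$ with $a+r=k$ and $1\le r\le J$. It is assigned $(m+4)M$ parity symbols.
\item Then, for $a=1,\dots,K$ and, within each $a$, for $r=J,\dots,r_a-1$, the \emph{tail stage} $(a,r)$ contains the symbol $S_{a,r+1}$ of every block. It is assigned $2e_r$ parity symbols, where
$$
e_r=\left\lceil M\,\frac{\phi(t)}{\phi(y_r)}\right\rceil,\qquad y_r=\frac{rt}{2m}.
$$
Since $y_r\ge t$, we have $e_r\le M$.
\end{itemize}
Each stage has at most $JM\le2^s$ symbols. Our code consists of the words in which all heads are zero and each stage is a codeword of a Reed--Solomon code over $\F_{2^s}$ with the assigned number of parity symbols. If this number is at least the length of the stage, we use the zero code. A stage is recovered whenever its number of erasures plus twice its number of errors does not exceed the assigned number.

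\begin{lemma}\label{lem:rate}
For small $t$, the rate of the code is at least $R'-o(1)$ for some $R'>R$.
\end{lemma}
\proof
We count redundant bits, divided by $Mn$, up to $o(1)$. The heads contribute at most $b(1-C)+Kt/m$. The diagonal stages contribute at most
$$
(K+J)(m+4)\,t/m=Kt(1+1/m)(1+4/m).
$$
For the tail stages, $\phi(t)\le t^2/2\sigma^2$ gives
$$
\sum_{r=J}^{r_a-1}\frac{\phi(t)}{\phi(y_r)}\le\sum_{r=J}^{r_a-1}\left(\frac{4m^2}{r^2}+\frac{2mBt}{\sigma^2r}\right)\le8+O\big(t\log(1/t)\big).
$$
Hence they contribute at most $16Kt/m+O(t^2\log(1/t))$. The total is at most
$$
b(1-C)+Kt\,(1+22/m+4/m^2)+O\big(t^2\log(1/t)\big).
$$
For small $t$, this is less than $b(1-C)+(1+25/m)Kt$, which equals $b(1-R)$ by (\ref{eq:t}).
\qed

\subsubsection*{Decoding}

The stages are decoded in order. When the diagonal stage $k$ begins, the first $\min(J,k-1-a)$ symbols of each layer $a\le k-1$ are known. In each block, the decoder goes through the layers $a=1,\dots,\min(K,k-1)$. If $r$ symbols of the current layer are known, it looks for a unique $(r,r-1)$-candidate. If there is one, it accepts it and moves to the next layer. Otherwise it stops. The symbols of stage $k$ in the accepted layers are computed from the candidates, and the others are marked as erased. The Reed--Solomon decoder is then applied.

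When the tail stage $(a,r)$ begins, the earlier layers are completely known. In each block, the decoder computes $S_{a,r+1}$ from the unique $(r,r/2)$-candidate, and guesses arbitrarily if there is no unique one. It then applies the Reed--Solomon decoder.

\begin{lemma}\label{lem:error}
For small $t$, the error probability is at most $\exp\big(-Mn(\phi(t)-o(1))\big)$.
\end{lemma}
\proof
The number of stages is bounded. It therefore suffices to bound the probability that a stage fails when all the earlier stages were decoded correctly.

\emph{Diagonal stages.} Call a block \emph{bad} if, given the true earlier layers, some layer has a false $(r,r-1)$-candidate for some $0\le r\le J$. By Lemma \ref{lem:hash}, this has probability at most $c'2^{-s}$, where $c'=cK(J+1)$. So more than $M/J$ blocks are bad with probability at most
$$
2^M(c'2^{-s})^{M/J}\le\exp\left(-Mn\left(\frac{t\ln2}{m^3}-o(1)\right)\right).
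$$
This suffices, because $\phi(t)\le t^2/2\sigma^2\le t\ln2/m^3$ for small $t$.

Define the \emph{excess} of a block as $\xi=\max_a(H_a-n\mu_a)^+$. A block that is not bad produces no errors. Consider its symbol $S_{a,r}$ in the current stage. Every layer $a'\le a$ has at least $r-1$ known symbols. If $\xi\le(r-2)s$, the true words of all these layers are candidates, so they are all accepted. Thus $S_{a,r}$ can be erased only if $r<\xi/s+2$. A diagonal contains at most one symbol of the block for each $r$. Consequently \emph{the block contributes at most $\xi/s+2$ erasures to any diagonal stage}.

Let $\xi_1,\dots,\xi_M$ be the excesses of the blocks. Suppose that $\sum_i\xi_i\le Mnt$ and that at most $M/J$ blocks are bad. Recall that $nt\le ms$. The number of erasures plus twice the number of errors is then at most
$$
\frac{Mnt}s+2M+2J\cdot\frac MJ\le(m+4)M ,
$$
and the stage is recovered.

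It remains to bound the total excess. Put $\lambda=t/(\sigma^2+Bt)$. By (\ref{eq:mgf}),
$$
\E e^{\lambda\xi}\le1+\sum_a\E e^{\lambda(H_a-n\mu_a)}\le(K+1)\,e^{n(\lambda t-\phi(t))}.
$$
Therefore $\Pr(\sum_i\xi_i>Mnt)\le(K+1)^Me^{-Mn\phi(t)}$. Since $n\to\infty$, this has the required form.

\emph{Tail stages.} In stage $(a,r)$, a block errs only if $H_a>n\mu_a+rs/2$ or a false $(r,r/2)$-candidate exists. We have $rs/2\ge ny_r$, and $\phi(y)\le y/2\le y\ln2$. By (\ref{eq:mgf}) and Lemma \ref{lem:hash}, the block errs with probability at most
$$
e^{-n\phi(y_r)}+c\,2^{-ny_r}\le(c+1)\,e^{-n\phi(y_r)} .
$$
Hence more than $e_r$ blocks err with probability at most
$$
2^M\big((c+1)e^{-n\phi(y_r)}\big)^{e_r}\le(2c+2)^Me^{-Mn\phi(t)},
$$
which again has the required form.
\qed

\noindent{\bf Proof of Theorem \ref{thm:main}}\
By Lemma \ref{lem:error}, (\ref{eq:t}) and the definition of $\sigma$, the exponent per channel use is at least
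$$
\frac{\phi(t)}b=\frac{(C-R)^2}{2V}\cdot\frac1{(1+25/m)^2\,(1+1/m)^2\,(1+Bt/\sigma^2)} .
$$
Choose first $m$ large and then $R_0$ close to $C$, so that the second factor exceeds $1-\epsilon/2$. By Lemma \ref{lem:rate}, the rate exceeds $R$ for large $M$. Consecutive values of $Mnb$ have ratio tending to $1$, so padding with zeros gives every large length.

The chain is a finite object independent of $N$. Since $n=O(\log N)$, there are only polynomially many inner words, inner noise patterns and multipliers. The multipliers and the candidates can therefore be found by enumeration. Encoding consists of Reed--Solomon encoding of the stages, followed by the inverse of the inner map in each block. Thus construction, encoding and decoding all take polynomial time.
\qed

\section{Summary and Conclusions}

Our aim was to determine how reliable an efficiently decoded code decomposition can be. Near capacity, it can be asymptotically as reliable as the best code under maximum-likelihood decoding. Table \ref{tbl} compares the exponents.

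\begin{table}[h]
\centering
\begin{tabular}{|l|c|}
\hline
Scheme & Exponent as $\delta=C-R\to0$\\
\hline
Polar codes with a fixed kernel \cite{Korada,Presman} & $0$\\
Concatenated codes \cite{Forney} & $\Theta(\delta^3)$\\
Multilevel concatenated codes \cite{BZ} & $(1+o(1))\,\delta^2/8V$\\
Theorem \ref{thm:main} & $(1-o(1))\,\delta^2/2V$\\
\hline
Upper bound for all codes \cite{SGB} & $(1+o(1))\,\delta^2/2V$\\
\hline
\end{tabular}
\caption{Error exponents near capacity. The first four schemes are decoded in polynomial time.}\label{tbl}
\end{table}

The result is asymptotic. The balanced chains are very long, and the degree of the polynomial running time depends on the channel, on $\epsilon$ and on $R$.

We have not attained $\Esp(R)$ exactly at a fixed rate, and Theorem \ref{thm:upper} shows that our method cannot. When the diagonal stages end, a constant fraction of the information bits has been decided, while the parity bits of the tail are still unused. Whether some polynomial-time decoder attains $\Esp(R)$ on the binary symmetric channel remains open. By Theorem \ref{thm:upper}, such a decoder would have to use almost all the redundancy before it commits to any constant fraction of the message.

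\end{document}
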